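\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ddb}{i\partial\bar{\partial}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\supp}{supp}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\setlist[enumerate]{label=\textnormal{(\roman*)},leftmargin=*}
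\numberwithin{equation}{section}

\begin{document}

\title[Shrinker-cone-expander transitions]{Shrinker-cone-expander transitions for the K\"ahler-Ricci flow through flips and divisorial contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the K\"ahler-Ricci flow on a polarised projective manifold passes self-similarly through any first singular time at which the volume does not collapse. Every tangent flow extends, as a blow-up limit of the Song-Tian continuation, to an eternal solution that is a shrinking soliton for $t<0$, a K\"ahler cone at $t=0$, and an expanding soliton for $t>0$. No assumption is made on symmetry, on the curvature, or on the singularities of the tangent flow. We then show that the expander lives on a log terminal modification of the cone. This is the canonical model whenever the shrinker has canonical singularities, in particular at every Type I singularity.
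\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A K\"ahler metric $\omega$ with Ricci form $\rho_\omega$ is a \emph{gradient K\"ahler-Ricci soliton} if
\[
\rho_\omega+\ddb f=\pm\omega
\]
for a function $f$ whose gradient, the \emph{soliton vector field}, is real holomorphic. With the plus sign it is a \emph{shrinker}, and with the minus sign an \emph{expander}. Under the K\"ahler-Ricci flow, an asymptotically conical shrinker flows into its cone, whereas an asymptotically conical expander flows out of its cone.

Feldman, Ilmanen, and Knopf \cite{FIK} found that the two can be joined. Their shrinker on the blow-up of $\C^n$ has the same cone as one of Cao's expanders on $\C^n$ \cite{Cao}, and the resulting eternal flow blows down a divisor. Symmetric solutions that perform flips were given in \cite{Li,Song}. Song and Tian \cite{ST} continued the flow on a projective manifold through divisorial contractions and flips by solving a degenerate complex Monge-Amp\`ere equation. It is expected that every such surgery, seen at the parabolic scale, is a transition from a shrinker to an expander through a cone; see \cite{Song,JST}.

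Much is now known about the incoming half of this picture. Shrinkers are polarised Fano fibrations \cite{SZ}, and are unique on a given manifold \cite{EZ}. Babu, Conlon, and Deruelle \cite{BCD} set up a continuity method for toric shrinkers on anti-canonically polarised resolutions of cones, which are local models for the contractions in question; see \cite{WZ} for a construction of non-compact toric shrinkers. At a finite-time singularity, the scalar curvature satisfies a Type I bound \cite{JS}, and Bamler's tangent flows are shrinkers on klt Fano fibrations \cite{HZ}. On surfaces, all singularities are of Type I \cite{CHM,CCHZ}.

Less is known about the outgoing half. A K\"ahler cone with smooth link is the cone of a smooth expander precisely when its canonical model is smooth \cite{CD,CDS}. Flows starting from isolated conical singularities are modelled on such expanders in the situations studied by Gianniotis-Schulze \cite{GS} and Chen-Hallgren-Lavoyer \cite{CHL}; the latter is the closest precedent for our results. These works start from a metric that is known to be conical and from a smooth expander. At a general singularity of the flow, neither is available. The contracted locus need not map to points, the flipped variety is usually singular, and the complex structure can jump in the blow-up limit.

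In this article, we establish the transition at every volume non-collapsing first singularity of the flow on a polarised projective manifold.

\subsection{Main results}\label{sec-main}
Let $M$ be a projective manifold of dimension $n$, and let $\omega(t)$, $t<0$, solve $\partial_t\omega=-\rho_\omega$ with first singular time $0$ and initial class in $2\pi H^2(M,\Q)$. Assume that the volume does not tend to zero as $t\to0$. By Kawamata's theorems \cite{KM}, the limiting class defines a birational morphism $\pi:M\to Y$ onto a normal projective variety, and $-K_M$ is $\pi$-ample. Set
\[
M^\circ:=M\setminus\Exc(\pi),\qquad M^+:=\Proj_Y\bigoplus_{j\geq0}\pi_*\mathcal O(jK_M).
\]
The variety $M^+$ exists by \cite{BCHM}. When $\pi$ is extremal, it is the flip or the target of the divisorial contraction. For small $t>0$, we write $\omega(t)$ for the Song-Tian continuation of the flow on $M^+$, which is smooth across $t=0$ on $M^\circ$; see Proposition \ref{ST}.

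Given $\tau_i\to0^+$, set $\omega_i(t):=\tau_i^{-1}\omega(\tau_it)$. A \emph{tangent flow} is a subsequential limit of these flows for $t<0$, based at a point of the singular time slice. As we recall in Theorem \ref{HZ}, it is a shrinker $(Z,\omega_Z,f)$ on a klt variety, with a Fano fibration $\varpi:Z\to C_0$ over an affine cone. Convergence takes place through open embeddings $\iota_i$ into $M$ of an exhaustion of $Z_{\reg}$. Write $X:=\nabla f$, let $\gamma_\lambda$ be the flow of $\frac X2$, and let $\T$ be the compact torus generated by $JX$. Finally, let $Z^\circ$ be the set of regular points of $Z$ at which $\varpi$ is a local isomorphism.

\begin{mtheorem}[Self-similarity through the singular time]\label{thmA}
Let $(Z,\omega_Z,f)$ be any tangent flow. Then $\varpi$ is birational, and each compact subset of $Z^\circ$ is mapped into $M^\circ$ by $\iota_i$ for $i$ large. Along a subsequence, $\iota_i^*\omega_i(t)$ converges in $C^\infty_{\loc}(Z^\circ\times\R)$ to a $\T$-invariant K\"ahler-Ricci flow $\omega_\infty(t)$ with
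\begin{equation}\label{selfsim}
\omega_\infty(t)=e^{-\lambda}\gamma_\lambda^*\,\omega_\infty(e^\lambda t)\qquad\text{for all }t,\lambda\in\R.
\end{equation}
Moreover:
\begin{enumerate}
\item $\omega_\infty(-1)$ is the shrinker $\omega_Z$.
\item $\omega_\infty(0)=\frac12\ddb r^2$ is a K\"ahler cone metric with $r\partial_r=X$. The radius $r$ extends to a continuous proper function on $C_0$ that vanishes only at the apex.
\item $\omega_\infty(1)$ is an expanding gradient K\"ahler-Ricci soliton with soliton vector field $-X$ and non-negative scalar curvature.
\end{enumerate}
\end{mtheorem}

The second result identifies the space on which the expander lives, and extends the convergence over the flipped locus.

\begin{mtheorem}[The expander]\label{thmB}
In the setting of Theorem \ref{thmA}, there is a $\T$-equivariant projective birational morphism $Z^+\to C_0$, which is an isomorphism over $\varpi(Z^\circ)$, and an exceptional divisor $D$ on $Z^+$ with coefficients of the form $1-\frac1k$, such that:
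\begin{enumerate}
\item $(Z^+,D)$ is klt and $K_{Z^+}+D$ is ample over $C_0$.
\item $\omega_\infty(1)$ extends to $Z^+$ as the curvature current of a locally bounded Hermitian metric on $K_{Z^+}+D$. Its soliton potential is locally bounded.
\item Let $p$ be a regular point of $Z^+$ that lies on no exceptional divisor of $Z^+\to C_0$, and let $T>0$. Then $\omega_\infty(t)$ is smooth near $p$ for $t>0$. There are holomorphic open embeddings $G_i:U\to M^+_{\reg}$ of a neighbourhood $U$ of $p$ with $G_i^*\omega_i(t)\to\omega_\infty(t)$ in $C^\infty_{\loc}(U\times(0,T])$.
\item If $Z$ has canonical singularities, then $Z^+$ is the canonical model of $C_0$, the morphism $Z^+\to C_0$ is small, and $D=0$. In this case, $\omega_\infty$ is determined by the shrinker alone, and no subsequence is needed in Theorem \ref{thmA}.
\end{enumerate}
\end{mtheorem}

At a Type I singularity $Z$ is smooth, so part (iv) applies and the convergence is smooth near every regular point of $Z^+$. For shrinkers of the kind considered in \cite{BCD}, we obtain the following.

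\begin{mcorollary}[The asymptotically conical case]\label{corC}
Suppose that $Z$ is smooth and that $\varpi$ is an isomorphism away from the apex. Then the shrinker and the expander are both asymptotic to the cone $\omega_\infty(0)$ at rate $O(r^{-2})$ with all derivatives. If the canonical model of $C_0$ is smooth, then $\omega_\infty(1)$ is the complete expander of \cite{CD}.
\end{mcorollary}

For $n=2$, the non-flat tangent flow is the shrinker of \cite{FIK}, by \cite{CHM,CCD}. Its two-sided extension is therefore the eternal solution described in the overview.

We point out what is not proved here. We treat only the first singular time, and we do not claim Gromov-Hausdorff convergence near the singularities of $Z^+$. When $Z$ is not canonical, we show neither that $D=0$ nor that $Z^+$ is independent of the subsequence.

Self-similarity for $t<0$ comes from Perelman's monotonicity formula. For $t>0$ we deduce it from a uniqueness theorem instead. The difficulty is to determine the singularities of the limit along $Z\setminus Z^\circ$. They are governed by the algebra $S$ of those pluricanonical forms on $Z$ that are limits of twisted pluricanonical forms on $M$. The key observation is that $S$ is preserved by $X$, although $X$ need not be a limit of holomorphic vector fields on $M$; see Proposition \ref{invariance}. We then show that $S$ is a log canonical ring, which produces $Z^+$.

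Several ideas are borrowed. Sections are transplanted from the limit as in Donaldson-Sun \cite{DS}. Lemma \ref{level} adapts a bootstrap of Berndtsson-P\u aun \cite{BP} and Popa-Schnell \cite{PS}. That derivatives of a section lie in its multiplier ideals goes back to Ein-Lazarsfeld-Nakamaye \cite{ELN}. Section \ref{sec-algebra} follows the induction of Siu \cite{Siu} and P\u aun \cite{Paun}, in the logarithmic form of Hacon-McKernan \cite{HM}, and uses Shokurov's notion of saturation \cite{Sho}.

\subsection{Outline of paper}
Section \ref{sec-prelim} recalls the Song-Tian continuation and the structure of tangent flows, and proves a maximum principle across the singular time. In Section \ref{sec-lift}, we lift sections from $Z$ to $M$. Section \ref{sec-algebra} identifies the algebra of liftable sections. The a priori estimates are in Section \ref{sec-estimates}. Theorem \ref{thmA} is proved in Section \ref{sec-A}, and Theorem \ref{thmB} and Corollary \ref{corC} in Section \ref{sec-B}.

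\section{Preliminaries}\label{sec-prelim}

We write $\Delta_\omega=\tr_\omega\ddb$ and $R_\omega=\tr_\omega\rho_\omega$, and $\Box=\partial_t-\Delta_{\omega(t)}$ along a flow. Line bundles are written additively. For a finite set $V$ of sections, $|V|^2:=\sum_{\sigma\in V}|\sigma|^2$. Constants $C$ may change from line to line and do not depend on $i$.

\subsection{Potentials and subsolutions}\label{sec-pot}
After a parabolic rescaling, we may assume that the flow is defined at $t=-1$ and that
\[
[\omega(t)]=2\pi c_1(N+tK_M),\qquad N=\pi^*H,
\]
where $H$ is very ample on $Y$ and $H+2K_{M^+}$ is ample on $M^+$. Give $K_M$ the Hermitian metric induced by $\omega(-1)$, and give $N$ a metric with curvature $\omega(-1)-\rho_{\omega(-1)}$. Then $jK_M+\kappa N$ has curvature
\[
\theta(j,\kappa):=\kappa\,\omega(-1)-(j+\kappa)\rho_{\omega(-1)}.
\]
We use this notation for real $j,\kappa$ as well. Note that $\theta(-1,1)=\omega(-1)$. The \emph{potential} of the flow is the function $u$ with $u(-1)=0$ and $\dot u=\log(\omega(t)^n/\omega(-1)^n)$. It satisfies
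\begin{equation}\label{potential}
\omega(t)=\theta(t,1)+\ddb u(t),\qquad \ddot u=-R_{\omega(t)}.
\end{equation}

For a holomorphic section $\alpha$ of $jK_M+\kappa N$, or of $T^*M\otimes(jK_M+\kappa N)$, define
\[
\|\alpha\|_t^2:=|\alpha|^2\,e^{-j\dot u-\kappa(u-t\dot u)},
\]
where the factor $T^*M$, if present, is measured with $\omega(t)$. This is a pointwise norm. At time $t=j/\kappa$, it equals $|\alpha|^2e^{-\kappa u}$.

\begin{lemma}\label{subsol}
Wherever the flow is smooth and $\alpha\neq0$, we have $\Box\log\|\alpha\|_t^2\leq\kappa n$.
\end{lemma}

\begin{proof}
Locally, $\alpha$ is the product of a holomorphic function or $1$-form with powers of frames of $K_M$ and $N$. The logarithm of the $\omega(t)$-norm of a holomorphic function or $1$-form is a subsolution of the heat equation, by the Bochner formula. For a frame of $K_M$, it is a solution. The metric $|\cdot|^2e^{-(u-t\dot u)}$ on $N$ has curvature $\omega(t)+t\rho_{\omega(t)}$. Hence for a frame $e$ of $N$, $\Box\log\|e\|_t^2=-tR_{\omega(t)}+(n+tR_{\omega(t)})=n$.
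\end{proof}

\subsection{The Song-Tian continuation}
By the negativity lemma \cite[Lemma 3.39]{KM}, $\pi_*\mathcal O(jK_M)=\mathcal O(jK_Y)$ for $j\geq1$. Thus $M^+\to Y$ is small. Since $\Exc(\pi)$ is covered by contracted $K_M$-negative curves, every section of $jK_M+\kappa N$ with $j\geq1$ vanishes on $\Exc(\pi)$.

Let $b_M:=\frac1m\log|V|^2$, where $V$ is a basis of $H^0(M,m(K_M+N))$ and $m$ is sufficiently divisible. This function is smooth on $M^\circ$ and tends to $-\infty$ along $\Exc(\pi)$. Let $\omega_Y$ be the curvature of a Fubini-Study metric on $H$. Choose a finite set $V'\subset H^0(Y,kH)$ with common zero set $\pi(\Exc(\pi))$, and put $\ell:=C-\log|V'|^2_{FS}\geq1$.

\begin{prop}[Song-Tian \cite{ST}]\label{ST}
The flow extends to a smooth K\"ahler-Ricci flow on $M^\circ\times[-1,1]$ such that:
\begin{enumerate}
\item $|u(t)-\max\{t,0\}\,b_M|\leq C$.
\item $|\dot u|\leq C\ell$ and $e^{-C\ell}\omega(-1)\leq\omega(t)\leq e^{C\ell}\omega(-1)$.
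\item For $t>0$, it is the weak K\"ahler-Ricci flow on $M^+$. It has locally bounded potentials there and is smooth on $M^+_{\reg}$.
\end{enumerate}
\end{prop}

The construction does not require $\pi$ to be extremal, and we recall it briefly. Take a smooth model $\tilde M$ dominating $M$ and $M^+$, isomorphic to $M$ over $M^\circ$. It can be chosen to carry a K\"ahler form $\tilde\omega$ that equals $\omega_Y+\ddb\psi$ on $M^\circ$, with $-\psi$ comparable to $\ell$. For $t\geq0$, the flow is the equation
\[
\dot\varphi=\log\frac{(\chi_t+\ddb\varphi)^n}{\Omega},\qquad \chi_t=(1-t)\omega_Y+t\bigl(\theta(1,1)+\ddb b_M\bigr)\geq c\,\omega_Y,
\]
where $\log(\Omega/\tilde\omega^n)\geq-C\ell$ is quasi-plurisubharmonic with analytic singularities. One replaces $\chi_t$ by $\chi_t+\eps\tilde\omega$, regularises $\Omega$, and starts from the potential at a time slightly before $0$. The solutions are uniformly bounded, by comparison with the elliptic solutions of \cite{DP}. The bounds (i) and (ii) hold for $t<0$ by \cite{TZ}. The maximum principle, applied to $\pm\dot\varphi-A(\varphi-c\psi)$ and to $\log\tr_{\tilde\omega}\omega-A(\varphi-c\psi)$ with $A$ large, propagates (ii) to $t\geq0$. For the uniqueness of the limit and its regularity on $M^+_{\reg}$, see \cite{ST,BG}.

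\begin{lemma}\label{Rlower}
We have $R_{\omega(t)}\geq-C$ on $M^\circ\times[-1,1]$.
\end{lemma}

\begin{proof}
For small $h>0$, let $w(t):=\frac12(u(t+h)+u(t-h))-u(t)$ for $|t|\leq1-h$. The inequality $\log(\omega'^n/\omega^n)\leq\tr_\omega\omega'-n$ gives $\Box w\leq0$, and $w$ is bounded above by Proposition \ref{ST}(i).

The sections of $m(2K_M+N)$ define a $\theta(2,1)$-plurisubharmonic function $\psi_2=2b_M+O(1)$. The function $B:=u(t)-\frac{1+t}3\psi_2$ tends to $+\infty$ along $\Exc(\pi)$, uniformly for $|t|\leq1-h$. Since $\theta(t,1)=\frac{1+t}3\theta(2,1)+\frac{2-t}3\omega(-1)$,
\[
\Box B\geq\dot u-C+\tfrac n3e^{-\dot u/n}\geq-C.
\]
Apply the maximum principle to $w-\eps(B+Ct)$ and let $\eps\to0$. This gives $w\leq\sup w(-1+h)\leq Ch^2$, so that $\ddot u\leq C$.
\end{proof}

\begin{lemma}[Maximum principle across the singular time]\label{maxprin}
Let $w:M^\circ\times[0,t_1]\to[-\infty,\infty)$, $t_1\leq1$, be continuous, and smooth with $\Box w\leq0$ wherever it is finite. If $w\leq C\ell$, then $w\leq\sup w(0)$.
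\end{lemma}

\begin{proof}
The form $\Gamma:=k\omega_Y-\ddb\ell$ extends to a smooth semipositive form on a resolution of $M^+$, in the class $k[\omega_Y]-2\pi[F]$ for a divisor $F$ that is exceptional over $Y$. As $M^+\to Y$ is small, $F$ is exceptional over $M^+$. For $t>0$, $\omega(t)$ has bounded potentials on $M^+$, hence
\begin{equation}\label{flux}
\int_{M^\circ}\ddb\ell\wedge\omega(t)^{n-1}=2\pi F\cdot[\omega(t)]^{n-1}=0.
\end{equation}
The integrand is dominated by $(k\omega_Y+\Gamma)\wedge\omega(t)^{n-1}$, whose mass is bounded uniformly in $t$.

For $\Lambda$ large, take a concave function $G$ with $G'=1$ on $(-\infty,\frac\Lambda2]$, $G'=0$ on $[3\Lambda,\infty)$, and $G''\leq-c/\Lambda$ on $[\Lambda,2\Lambda]$. Stokes' theorem and \eqref{flux} give
\[
\frac c\Lambda\int_{\{\Lambda\leq\ell\leq2\Lambda\}}i\partial\ell\wedge\bar\partial\ell\wedge\omega(t)^{n-1}\leq\int_{M^\circ}G'(\ell)\,\ddb\ell\wedge\omega(t)^{n-1}\longrightarrow0\quad\text{as }\Lambda\to\infty.
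\]
Let $\chi_\Lambda:=\chi(\ell/\Lambda)$, where $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. It follows that $e_\Lambda(t):=\Lambda\int|\Delta_{\omega(t)}\chi_\Lambda|\,\omega(t)^n$ is uniformly bounded and tends to zero for each $t>0$.

We may assume that $\sup w(0)$ is finite. Let $\Psi$ be a smooth convex function with bounded derivative that vanishes exactly on $(-\infty,\sup w(0)]$. Then $\Psi(w)$ is a subsolution with $\Psi(w)\leq C\ell$. By Lemma \ref{Rlower}, $I_\Lambda(t):=\int\chi_\Lambda\Psi(w)\,\omega(t)^n$ satisfies $I_\Lambda'\leq CI_\Lambda+Ce_\Lambda$ and $I_\Lambda(0)=0$. Letting $\Lambda\to\infty$ gives $\Psi(w)=0$.
\end{proof}

\subsection{Tangent flows}
We use the following two results.

\begin{theorem}[Jian-Song \cite{JS}]\label{JS}
For $t<0$, we have $|R_{\omega(t)}|\leq C|t|^{-1}$ on $M$.
\end{theorem}

\begin{theorem}[{Bamler \cite{Bam2,Bam3}, Hallgren-Zhang \cite[Theorems A--C]{HZ}}]\label{HZ}
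Fix a conjugate heat kernel based at the singular time. Along a subsequence, the flows $\omega_i(t)$, $t<0$, converge to a singular shrinker $(Z,\omega_Z,f)$ with the following properties.
\begin{enumerate}
\item $Z$ is a simply connected klt variety. There is a projective morphism $\varpi:Z\to C_0$ with connected fibres onto a normal affine variety, and $-K_Z$ is $\varpi$-ample.
\item The torus $\T^\C$ acts algebraically on $Z\to C_0$, with $\T$ preserving $\omega_Z$ and $f$. The field $X$ has positive weight on every non-constant homogeneous function on $C_0$.
\item The metric $\omega_Z$ is smooth on $Z_{\reg}$ and has locally bounded potentials on $Z$. The singular set has Minkowski codimension at least four. The function $f$ is continuous and proper.
\item There are open embeddings $\iota_i$ into $M$ of an exhaustion of $Z_{\reg}$ such that $\iota_i^*J\to J$ and $\iota_i^*\omega_i(t)\to\omega_Z(t):=|t|\gamma^*_{-\log|t|}\omega_Z$ in $C^\infty_{\loc}(Z_{\reg}\times(-\infty,0))$.
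\end{enumerate}
\end{theorem}

Write $\rho_Z$ and $R_Z$ for the Ricci form and scalar curvature of $\omega_Z$. By Theorem \ref{JS}, $0\leq R_Z\leq C$. We normalise $f$ so that $\frac X2\cdot f=f-R_Z$; then $f\geq0$. A \emph{section of degree $j$} is a holomorphic section of $jK_Z$ on $Z_{\reg}$, and $|\sigma|$ denotes its norm with respect to $\omega_Z$. Since $\mathcal L_{X/2}\,\omega_Z^n=(n-R_Z)\omega_Z^n$, every $\T$-eigensection $\sigma$ of degree $j$ satisfies
\begin{equation}\label{weight}
\tfrac X2\cdot\log|\sigma|^2=\text{const.}+jR_Z=O(1).
\end{equation}

\begin{lemma}\label{geomZ}
\begin{enumerate}
\item The limit $f_0:=\lim_{\lambda\to\infty}e^{-\lambda}\gamma_\lambda^*f$ descends to a continuous function on $C_0$ that vanishes only at the apex. It satisfies $|f-f_0|\leq C$ and $\gamma_\lambda^*f_0=e^\lambda f_0$. If $u$ is the potential of $\omega_Z(t)$, then $f+u(t)\to f_0$ uniformly as $t\to0^-$.
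\item Algebraic sections satisfy $|\sigma|\leq C(1+f)^C$. For $g$ in a compact subset of $\T^\C$, we have $g^*f\leq C(1+f)$ and $|\log(g^*\omega_Z^n/\omega_Z^n)|\leq C\log(2+f)$.
\item Let $\sigma$ and the elements of the finite sets $V_k$ be algebraic sections, and let $c_k\geq0$. If the measure $|\sigma|^2\prod_k|V_k|^{-2c_k}\omega_Z^n$ is locally finite on $Z$, then it integrates $e^{-\eps f}$ for all $\eps>0$.
\item The group $H_1(Z_{\reg},\mathbb Z)$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\partial_\lambda(e^{-\lambda}\gamma_\lambda^*f)=-e^{-\lambda}\gamma_\lambda^*R_Z$, so the limit is uniform. Next, $|\dot u|\leq C|\log|t||$. The functions $f+u-t\dot u$ and $|t|\gamma_{-\log|t|}^*f$ agree at $t=-1$ and both have time derivative $tR_{\omega_Z(t)}$, so they coincide. Hence $f+u(t)\to f_0$. As $\ddb(f+u(t))=\omega_Z(t)+t\rho_Z$, the continuous function $f_0$ is plurisubharmonic, and so is constant on the fibres of $\varpi$. It is positive away from the apex because it is proper and homogeneous.

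(ii) If $\sigma$ locally generates a Cartier multiple $jK_Z$, then $\ddb(\log|\sigma|^2+jf)=j\omega_Z$. Thus $\log|\sigma|$ is locally bounded, by Theorem \ref{HZ}(iii) and normality. For $f$ large we have $\frac f2\leq\frac X2\cdot f\leq f$, so \eqref{weight} gives the first bound. It also gives $|\log|V_0||\leq C\log(2+f)$ for a finite set $V_0$ of eigensections generating a Cartier multiple $-mK_Z$, and this implies the last bound. Finally, $g^*f_0\leq Cf_0$ by homogeneity.

(iii) Let $y=(y_k)$ be homogeneous generators of $\C[C_0]$. Then $\log(2+|y|)$ is comparable to $\log(2+f)$. Up to powers of $1+|y|$, we may therefore replace $\omega_Z^n$ by the volume form defined by $V_0$, both in the measure and in the norms. The measure is then monomial on a log resolution of a projective compactification of $Z$. Since $\varpi$ is proper, $|y|$ has a pole along each divisor at infinity. So the measure integrates $(1+|y|)^{-A}$ for $A$ large.

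(iv) A resolution of $Z$ that is an isomorphism over $Z_{\reg}$ is simply connected by \cite{Tak}. Its exceptional divisors are independent in rational cohomology by the negativity lemma. Hence $b_1(Z_{\reg})=0$.
\end{proof}

\subsection{The rescaled line bundles}
Replacing $\tau_i$ by $(1+o(1))\tau_i$ does not change the limits that we consider. We may thus assume that any given integer divides $\tau_i^{-1}$ for $i$ large. With $N_i:=\tau_i^{-1}N$, the multiple $\kappa N_i$ is then a line bundle for each $\kappa\in\Q$ and $i$ large.

We apply Section \ref{sec-pot} to $\omega_i(t)$ and $N_i$, and write $\theta_i(j,\kappa)$, $u_i(t)$, and $\omega_i:=\omega_i(-1)$. By Lemma \ref{Rlower}, for each fixed $T$,
\begin{equation}\label{concave}
\ddot u_i\leq C\tau_i,\qquad\text{hence}\qquad \dot u_i\leq o(1)\quad\text{and}\quad u_i\leq o(1)\quad\text{on }M^\circ\times[-1,T].
\end{equation}
In particular, each $u_i(t)$ extends to a $\theta_i(t,1)$-plurisubharmonic function on $M$. By Theorem \ref{JS},
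\begin{equation}\label{u0}
|u_i(0)|\leq C,\qquad\text{and}\qquad|u_i|+|\dot u_i|+|\ddot u_i|\leq C\quad\text{on }M\times[-2,-1].
\end{equation}

For $k\geq1$, the curvature of $\iota_i^*(N_i/k)$ converges to $\ddb f/k$. Along a subsequence, these Hermitian bundles with connection converge, after gauge transformations, to the trivial bundle with metric $e^{-f/k}$ twisted by a flat unitary bundle $F_k$; cf.~\cite{DS}. We have $F_{kl}^{\otimes l}=F_k$ for all $l$, so $F_k$ is trivial by Lemma \ref{geomZ}(iv). Thus the whole sequence converges. Fix such identifications, compatibly in $k$. It then makes sense for sections of $jK_M+\kappa N_i$ to converge to a section $\sigma$ of degree $j$, and their squared norms converge to $|\sigma|^2e^{-\kappa f}$. We suppress $\iota_i$ from now on.

\section{Lifting sections from the tangent flow}\label{sec-lift}

\subsection{Lifts}
\begin{definition}
Let $\sigma$ be a section of degree $j\in\mathbb Z$, and let $\kappa\in\Q_{>0}$. A \emph{lift of $\sigma$ at level $\kappa$} is a sequence $s_i\in H^0(M,jK_M+\kappa N_i)$, defined for $i$ large, with $s_i\to\sigma$ in $C^\infty_{\loc}(Z_{\reg})$ and $\int_M|s_i|^2\omega_i^n\leq C$. The lift is \emph{tight} if these integrals converge to $\int_Z|\sigma|^2e^{-\kappa f}\omega_Z^n$. We call $\sigma$ \emph{liftable} if it has a lift at some level.
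\end{definition}

Given two lifts $s_i,s_i'$ of the same degree and level, their \emph{Wronskian} $\alpha_i:=s_i\nabla s_i'-s_i'\nabla s_i$ is a holomorphic bundle-valued $1$-form.

\begin{lemma}\label{sup}
For each $T$, we have $\|s_i\|_t+\|\alpha_i\|_t\leq C$ on $M^\circ\times[-1,T]$. Moreover, $\int_M|\alpha_i|^2\omega_i^n\leq C$.
\end{lemma}

\begin{proof}
For $t'<t<0$, the heat kernel of the flow is bounded by $C(t-t')^{-n}$ \cite{Zhang}, \cite[Theorem 7.1]{Bam1}. This bound is scale invariant. By \eqref{u0}, $\|s_i\|_t^2$ has bounded integral at time $-2$. By Lemma \ref{subsol}, it is therefore bounded pointwise for $t\in[-\frac32,-1]$. At time $-\frac32$, the curvature of $\|\cdot\|_t$ has bounded trace. An integration by parts then bounds $\nabla s_i$ and $\nabla s_i'$ in $L^2$, and hence $\alpha_i$ as well. By Lemma \ref{subsol} again, $\alpha_i$ is bounded in $L^2$ and in $L^\infty$ at time $-1$.

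The pointwise bounds propagate up to time $0$ by the maximum principle on $M$. They propagate beyond it by Lemma \ref{maxprin}, whose growth hypothesis holds for each fixed $i$ by Proposition \ref{ST}(ii).
\end{proof}

In particular, a product of lifts is a lift of the product. A section with a lift at level $\kappa$ satisfies $|\sigma|^2\leq Ce^{\kappa f}$.

\subsection{The $L^2$-estimate}
\begin{prop}\label{lift}
Let $\sigma$ be a section of degree $j$, and let $\kappa\in\Q_{>0}$. Then $\sigma$ has a tight lift at level $\kappa$ in each of the following cases.
\begin{enumerate}
\item $\sigma$ is algebraic and $j\leq0$.
\item There are a constant $c>0$, quasi-plurisubharmonic functions $w_i\leq C$ on $M$, and a continuous function $w$ on a dense Zariski open set $Z'\subset Z_{\reg}$, such that $w_i\geq w-o(1)$ locally uniformly on $Z'$ and
\[
\theta_i(j-1,\kappa)+\ddb w_i\geq c\,\omega_i,\qquad\int_{Z'}|\sigma|^2e^{-\kappa f-w}\omega_Z^n<\infty.
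\]
\end{enumerate}
\end{prop}

\begin{proof}
We first record a general estimate. Suppose that $\theta_i(j-1,\kappa)+\ddb w_i\geq\hat\omega_i$ for K\"ahler forms $\hat\omega_i$ converging locally smoothly to a K\"ahler form $\hat\omega$ on $Z_{\reg}$. Let $\chi\in C_c^\infty(Z_{\reg})$, and suppose that $w_i\geq w-o(1)$ on $\supp\chi$, with $w$ continuous there. Transplant $\chi\sigma$ to a smooth section $\tilde s_i$ of $jK_M+\kappa N_i$. Then $\bar\partial\tilde s_i$ is supported in $\supp\chi$ and converges uniformly to $\sigma\bar\partial\chi$. The $L^2$-estimate for $(n,1)$-forms \cite{Dem} gives holomorphic sections $s_i$ with
\begin{equation}\label{horm}
\limsup_{i\to\infty}\int_M|s_i-\tilde s_i|^2e^{-w_i}\omega_i^n\leq\int_Z|\bar\partial\chi|^2_{\hat\omega}\,|\sigma|^2e^{-\kappa f-w}\omega_Z^n.
\end{equation}
If $w_i\leq C$ and the right-hand side tends to zero along a sequence of cut-offs exhausting a dense Zariski open set, then a diagonal argument gives a tight lift.

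(i) Let $t_0:=(j-1)/\kappa<0$. Take $w_i:=\kappa u_i(t_0)$, which is uniformly bounded, and $\hat\omega_i:=\kappa\,\omega_i(t_0)$. Up to scale, $\hat\omega$ is the pullback of $\omega_Z$ by some $\gamma_\lambda$. By Theorem \ref{HZ}(iii), we can cut off near the singular set with arbitrarily small energy on bounded sets. We cut off at infinity using $\gamma_\lambda^*f$. Lemma \ref{geomZ}(ii),(iii) then show that the right-hand side of \eqref{horm} tends to zero.

(ii) Choose a non-zero algebraic section $\beta$ of a Cartier multiple $-mK_Z$ that vanishes on $Z\setminus Z'$. By (i), it has a lift $\beta_i$ at level $m$, which we scale so that $|\beta_i|\leq\frac12$. For $\Lambda$ large, put $x_i:=\log(|\beta_i|^2+e^{-2\Lambda})\in[-2\Lambda,0]$. Since $\theta_i(-m,m)=m\omega_i$, we have $\ddb x_i\geq-m\omega_i$, and so
\[
\hat\omega_i:=c\,\omega_i+\ddb e^{x_i/\Lambda}\geq\tfrac c2\omega_i+e^{-2}\Lambda^{-2}\,i\partial x_i\wedge\bar\partial x_i.
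\]
Let $x:=\lim x_i$. Take for $\chi$ a fixed function of $x/\Lambda$, equal to $1$ where $x\geq-\Lambda$ and to $0$ where $x\leq-\frac32\Lambda$. Its support is compact in $Z'$, and $|\bar\partial\chi|_{\hat\omega}\leq C$ independently of $\Lambda$. Apply \eqref{horm} with the weights $w_i+e^{x_i/\Lambda}$. The right-hand side is at most $C\int_{\{x\leq-\Lambda\}}|\sigma|^2e^{-\kappa f-w}\omega_Z^n$, which tends to zero as $\Lambda\to\infty$.
\end{proof}

\begin{corollary}\label{adjoint}
Let $V_1,\dots,V_p$ be finite sets of sections, each containing a non-zero algebraic section. Suppose that the elements of $V_k$ have degree $j_k$ and have lifts at level $\kappa_k$. Let $c_k\geq0$ satisfy $c:=\sum c_kj_k-(j-1)>0$, and let $\kappa\geq c+\sum c_k\kappa_k$ be rational. Then a section $\sigma$ of degree $j$ has a tight lift at level $\kappa$, provided that
\[
\int_Z|\sigma|^2\prod_k|V_k|^{-2c_k}\,e^{-(\kappa-\sum c_k\kappa_k)f}\,\omega_Z^n<\infty.
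\]
\end{corollary}

\begin{proof}
Let $V_{k,i}$ be the set of lifts of $V_k$, and put $\kappa':=\kappa-c-\sum c_k\kappa_k$. We have
\[
(j-1,\kappa)=\sum c_k(j_k,\kappa_k)+c(-1,1)+\kappa'(0,1).
\]
By Lemma \ref{sup} and \eqref{u0}, Proposition \ref{lift}(ii) applies to $w_i:=\sum c_k\log|V_{k,i}|^2+\kappa'u_i(0)$.
\end{proof}

\subsection{Birationality}
Fix a lift $h_i\in H^0(M,N_i)$ of the constant function $1$ at level $1$.

\begin{lemma}\label{birational}
The morphism $\varpi$ is birational. Each form $dy_1\wedge\dots\wedge dy_n$ with $y_k\in\C[C_0]$ is liftable, and each compact subset of $Z^\circ$ lies in $M^\circ$ for $i$ large.
\end{lemma}

\begin{proof}
Suppose that $d:=\dim C_0<n$. A general fibre of $\varpi$ meets the singular set of $Z$ in codimension at least two. By Bertini's theorem, it contains a smooth compact curve $\Gamma\subset Z_{\reg}$ that is cut out transversally, near $\Gamma$, by $d$ regular functions and $n-d-1$ sections of some $-mK_Z$. Lift these equations by Proposition \ref{lift}(i). The lifts cut out a compact curve in $M$ close to $\Gamma$. Adding to them small multiples of lifts that do not vanish at a given point of $\Gamma$, we obtain such curves through every point of an open subset of $M$. The section $h_i$ has no zeros on these curves, so $\pi$ contracts them. This is impossible, as $\pi$ is birational.

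Let $\alpha_{k,i}$ be the Wronskian of $h_i$ with a lift of $y_k$ at level $1$. Then $\alpha_{k,i}\to dy_k$, and $\alpha_{1,i}\wedge\dots\wedge\alpha_{n,i}$ is a lift of $dy_1\wedge\dots\wedge dy_n$ by Lemma \ref{sup}. These lifts vanish on $\Exc(\pi)$, whereas their limits have no common zero on $Z^\circ$.
\end{proof}

We fix one such form $\eta:=dy_1\wedge\dots\wedge dy_n\neq0$.

\subsection{Independence of the level}
\begin{lemma}\label{level}
Let $j\geq1$ and $\kappa_0\geq0$.
\begin{enumerate}
\item A liftable section $\sigma$ of degree $j$ with $|\sigma|^2\leq Ce^{\kappa_0f}$ has a tight lift at every rational level $\kappa>\kappa_0$. In particular, a liftable algebraic section has lifts at every level.
\item Let $\sigma_k$ be liftable sections of degree $j$ with $|\sigma_k|^2\leq Ce^{\kappa_0f}$ uniformly in $k$. If $\sigma_k\to\sigma$ locally uniformly on $Z_{\reg}$, then $\sigma$ is liftable.
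\end{enumerate}
\end{lemma}

\begin{proof}
(i) Assume that $\sigma\neq0$. We first treat algebraic $\sigma$, with $V:=\{\sigma\}$. After that we treat general $\sigma$, with $V:=\{\sigma,\eta^j\}$, using that $\eta^j$ has lifts at every level.

Let $\kappa_*$ be the infimum of the levels at which $\sigma$ has a lift, and let $\kappa_1$ be such a level. For $c\in(0,1)$, put $c_1:=(j-1+c)/j<1$. Then $|\sigma|^2|V|^{-2c_1}\leq Ce^{(1-c_1)\kappa_0f}$. By Corollary \ref{adjoint}, $\sigma$ has a tight lift at every level greater than $c_1\kappa_1+(1-c_1)\kappa_0+c$. Letting $c\to0$ and $\kappa_1\to\kappa_*$, we obtain tight lifts at all levels greater than $\frac{j-1}j\kappa_*+\frac1j\kappa_0$. This forces $\kappa_*\leq\kappa_0$, and (i) follows.

(ii) Fix a rational $\kappa>\kappa_0$. By (i), each $\sigma_k$ has a tight lift at level $\kappa$, and the limiting $L^2$-norms are bounded in $k$. A diagonal sequence is a lift of $\sigma$.
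\end{proof}

\subsection{Torus invariance}
Let $S_j$ be the space of liftable \emph{algebraic} sections of degree $j$. Then
\[
S:=\bigoplus_{j\geq0}S_j
\]
is a graded algebra with $S_0=\C[C_0]$ and $\eta\in S_1$.

\begin{prop}\label{invariance}
The algebra $S$ is $\T^\C$-invariant. Every liftable section of degree $j\geq1$ is a locally uniform limit on $Z_{\reg}$ of elements of $S_j$.
\end{prop}

\begin{proof}
Let $\sigma\neq0$ be liftable of degree $j\geq1$. Let $(g_\zeta)_{\zeta\in\C}$ be a complex one-parameter subgroup of $\T^\C$. Put $\sigma_\zeta:=g_\zeta^*\sigma$ and $\sigma':=\partial_\zeta\sigma_\zeta|_{\zeta=0}$. By Lemmas \ref{sup} and \ref{geomZ}(ii),
\begin{equation}\label{orbit}
|\sigma_\zeta|\leq Ce^{Cf}\qquad\text{for $\zeta$ in any bounded set.}
\end{equation}

\begin{claim}\label{derivative}
The section $\sigma'$ is liftable.
\end{claim}

\begin{proof}[Proof of Claim \ref{derivative}]
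Let $\delta:=1/j$. A holomorphic function $\phi$ of one variable satisfies $4\partial_\zeta\partial_{\bar\zeta}|\phi|^\delta=\delta^2|\phi|^{\delta-2}|\phi'|^2$. Integrating against a cut-off function gives
\[
\int_{|\zeta|<1}|\phi'|^2|\phi|^{\delta-2}\leq C_\delta\sup_{|\zeta|\leq2}|\phi|^\delta.
\]
Apply this to $\zeta\mapsto\sigma_\zeta(z)$ for each $z$. By \eqref{orbit} and Fubini's theorem, there are $A$ and $\zeta$ with
\[
\int_Z|\partial_\zeta\sigma_\zeta|^2|\sigma_\zeta|^{\delta-2}e^{-Af}\omega_Z^n<\infty.
\]
Now $\partial_\zeta\sigma_\zeta=g_\zeta^*\sigma'$. Changing variables by $g_\zeta$ and using Lemma \ref{geomZ}(ii), we find that $\int|\sigma'|^2|\sigma|^{\delta-2}e^{-A'f}\omega_Z^n<\infty$ for some $A'$. Corollary \ref{adjoint} now applies, with $V_1=\{\sigma,\eta^j\}$, $c_1=1-\frac1{2j}$, and $\kappa$ large.
\end{proof}

By induction, all Taylor coefficients of $\zeta\mapsto\sigma_\zeta$ are liftable. By Cauchy's estimates, the Taylor polynomials satisfy \eqref{orbit} uniformly. So $\sigma_\zeta$ is liftable for every $\zeta$, by Lemma \ref{level}(ii). This proves the first assertion.

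The same lemma, applied to Riemann sums over $\T$, shows that the Fourier components of $\sigma$ are liftable. They are holomorphic eigensections of the coherent sheaf $\varpi_*\mathcal O(jK_Z)$ on a cone with positive weights, and are therefore algebraic. Finally, $\sigma$ is the limit of its Fej\'er means.
\end{proof}

\section{The algebra of liftable sections}\label{sec-algebra}

This section is purely algebraic. It uses the following saturation property of $S$.

\begin{lemma}[Saturation]\label{sat}
Let $V_k\subset S_{j_k}$ be non-zero finite sets, and let $c_k\geq0$ satisfy $\sum c_kj_k=j-1$. Let $\sigma$ be a rational $j$-canonical form on $Z$. If the measure $|\sigma|^2\prod_k|V_k|^{-2c_k}\omega_Z^n$ is locally finite, then $\sigma\in S_j$.
\end{lemma}

\begin{proof}
The form $\sigma$ is locally $L^2$ on $Z_{\reg}$, hence regular. Local finiteness amounts to finitely many strict inequalities on a log resolution. It therefore persists after multiplication by $|\eta|^{-2c}$ for small $c>0$. Now apply Lemma \ref{geomZ}(iii) and Corollary \ref{adjoint}.
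\end{proof}

Since $\sum c_kj_k=j-1$, this measure does not depend on $\omega_Z$. On a smooth birational model, its density is obtained by taking the coefficients of the forms in local coordinates. When each $V_k$ has only a divisorial base locus $A_k$, the density is locally comparable to $|g_A|^2$, where $g_A$ is a defining function of the $\R$-divisor $A=\operatorname{div}\sigma-\sum c_kA_k$. We call $A$ the \emph{divisor of the measure}.

By \cite[Proposition 2.36]{KM}, there is a log resolution $\hat Z\to Z$ on which the divisors of negative discrepancy are disjoint. Let $\hat D\geq0$ be their sum, with coefficients minus the discrepancies; then $\lfloor\hat D\rfloor=0$. Elements of $S_m$ are $m$-canonical forms on $\hat Z$ with poles bounded by $m\hat D$. Let $mB_m$ be the polar divisor of a general element. Then $B_m\leq B_{km}\leq\hat D$ for all $k\geq1$.

\begin{prop}\label{extension}
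For all $m\geq1$, we have $S_m=H^0(\hat Z,m(K_{\hat Z}+B_m))$.
\end{prop}

\begin{proof}
Write $B$ for $B_m$, and $\bar B$ for its support, which is a smooth divisor. Let $\sigma_*\in S_m$ be general, and let $0\neq\sigma\in H^0(\hat Z,m(K_{\hat Z}+B))$. The divisors $\Sigma:=\operatorname{div}\sigma+mB$ and $\Sigma_*:=\operatorname{div}\sigma_*+mB$ are effective, and $\Sigma_*$ contains no component of $\bar B$. Hence $(\hat Z,\bar B+\delta\Sigma_*)$ is plt for small $\delta>0$.

Since $\hat Z$ is birational over an affine variety, every line bundle on it has a non-zero section. We can thus choose a divisor $G\geq\bar B$ such that $pK_{\hat Z}+\lfloor pB\rfloor-G$ is generated by a finite set $W_p$ of $p$-canonical forms, for each $0\leq p<m$. For $j=km+p$, put $V_j:=\sigma^kW_p$. Its base divisor is $k\Sigma+G-\lfloor jB\rfloor$.

We show by induction that $V_j\subset S_j$. This is clear for $j=0$. Assuming it for $j$, consider the measure
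\[
|V_{j+1}|^2\,|V_j|^{-2(1-\eps)}\,|\sigma_*|^{-2\eps j/m}\,\omega_Z^n.
\]
With $k':=\lfloor(j+1)/m\rfloor\geq k$, its divisor is
\[
\bigl(k'-(1-\eps)k\bigr)\Sigma+\eps\bigl(G+jB-\lfloor jB\rfloor\bigr)-\bigl(\lfloor(j+1)B\rfloor-\lfloor jB\rfloor\bigr)-\tfrac{\eps j}m\Sigma_*.
\]
This is at least $-(1-\eps)\bar B-\frac{\eps j}m\Sigma_*$. So the measure is locally finite for small $\eps>0$, and $V_{j+1}\subset S_{j+1}$ by Lemma \ref{sat}.

In particular, $\sigma^kw\in S_{km}$ for all $k$ and a fixed non-zero $w\in W_0$. For $k$ large, the measure
\[
|\sigma|^2\,|\sigma^kw|^{-\frac{2(m-1)}{km}}\,\omega_Z^n=|\sigma|^{\frac2m}\,|w|^{-\frac{2(m-1)}{km}}\,\omega_Z^n
\]
is locally finite, because $Z$ is klt. Hence $\sigma\in S_m$. The other inclusion is clear.
\end{proof}

Let $B_\infty:=\lim_{k\to\infty}B_{k!}\leq\hat D$. By \cite[Theorem 1.2]{BCHM}, the klt pair $(\hat Z,B_\infty)$ has a log canonical model $(Z^+,D)$ over $C_0$. A priori, $D$ is only an $\R$-divisor. Its components are exceptional over $C_0$.

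\begin{theorem}\label{fg}
The coefficients of $D$ have the form $1-\frac1k$, and
\[
S_j=H^0\bigl(Z^+,\lfloor j(K_{Z^+}+D)\rfloor\bigr)\qquad\text{for all }j\geq1.
\]
\end{theorem}

\begin{proof}
Take a smooth model $q:W\to Z^+$ dominating $\hat Z$ such that $P:=q^*(K_{Z^+}+D)=K_W+D_W$, with $D_W$ supported on a simple normal crossing divisor. The coefficients of $D_W$ are less than $1$. Along the divisors of $\hat Z$, they are at most those of $B_\infty$. By the defining property of the log canonical model, $S_j\subset H^0(W,jK_W+\lfloor jD_W\rfloor)$. As $\lfloor jD_W\rfloor\leq\lceil(j-1)D_W\rceil$, the displayed equality follows from
\begin{equation}\label{roundup}
H^0\bigl(W,jK_W+\lceil(j-1)D_W\rceil\bigr)\subset S_j.
\end{equation}

To prove \eqref{roundup}, note that $P$ is nef over $C_0$. So there is an effective divisor $G$, containing the strict transform of $\supp\hat D$, such that $mK_W+\lfloor mD_W\rfloor-G$ is globally generated for every $m\geq1$. Let $V$ be a finite generating set. Along a component of $\hat D$ that has coefficient $b$ in $B_\infty$, the elements of $V$ have poles of order at most $mb-1$. They have no other poles on $\hat Z$. By Proposition \ref{extension}, their $k$-th powers lie in $S_{km}$ for $k$ sufficiently divisible. For $\sigma$ in the left-hand side of \eqref{roundup}, the divisor of the measure $|\sigma|^2|V|^{-2(j-1)/m}\omega_Z^n$ is at least
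\[
-\lceil(j-1)D_W\rceil+\tfrac{j-1}m\bigl(\lfloor mD_W\rfloor-G\bigr).
\]
As $m\to\infty$, this tends to a simple normal crossing divisor with coefficients greater than $-1$. So the measure is locally finite for $m$ large, and Lemma \ref{sat} gives \eqref{roundup}.

Now let $E$ be a component of $D$, with coefficient $d\in(0,1)$. Since $E$ is not $q$-exceptional, we can write $P\sim_\R A+F$, with $A$ ample and $F$ effective and not containing $E$. The divisor $jK_W+\lceil(j-1)D_W\rceil-\lfloor lF\rfloor$ is numerically $(j-1-l)P+lA$, up to a divisor in a bounded set. It is therefore globally generated for a fixed large $l$ and all $j>l$. By \eqref{roundup}, some element of $S_j$ then has a pole of order exactly $\lceil(j-1)d\rceil$ along $E$. Consequently
\[
\lceil(j-1)d\rceil-(j-1)d\leq d\qquad\text{for all }j>l.
\]
The supremum of the left-hand side is $1$ if $d$ is irrational, and is $1-\frac1k$ if $d$ has denominator $k$. Hence $d=1-\frac1k$.
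\end{proof}

Thus $Z^+=\Proj S$, and $\T^\C$ acts on $(Z^+,D)$ by Proposition \ref{invariance}. By Lemma \ref{birational}, $S_1$ generates $K_Z$ on $Z^\circ$. So $Z^+\to C_0$ is an isomorphism over $\varpi(Z^\circ)$, and we regard $Z^\circ$ as an open subset of $Z^+$.

\section{A priori estimates}\label{sec-estimates}

\subsection{Smooth compactness}
\begin{prop}\label{compact}
Along a subsequence, $u_i$ converges in $C^\infty_{\loc}(Z^\circ\times\R)$ to the potential $u$ of a K\"ahler-Ricci flow $\omega_\infty(t)$. This flow equals $\omega_Z(t)$ for $t<0$, and $\ddot u=-R_{\omega_\infty(t)}\leq0$.
\end{prop}

\begin{proof}
Fix a compact set $Q\subset Z^\circ$ and an integer $T\geq1$. Finitely many elements of $S_1$ have no common zero on $Q$. By Lemma \ref{level}, they have lifts $s_i$ at level $\kappa=(2T)^{-1}$. Lemma \ref{sup} at time $2T$ gives $|s_i|^2e^{-\kappa u_i(2T)}\leq C$, so that $u_i(2T)\geq-C$ on $Q$. Together with \eqref{concave}, this yields $|u_i|+|\dot u_i|\leq C$ on $Q\times[-1,T]$.

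Next, apply Lemma \ref{sup} to the Wronskians that converge to the differentials of a set of generators of $\C[C_0]$. These span the cotangent bundle over $Q$, so $\omega_i(t)\geq C^{-1}\omega_i$ on $Q\times[-1,T]$. The upper bound on the volume form then gives $\omega_i(t)\leq C\omega_i$. The interior estimates of \cite{ShW} bound all derivatives.
\end{proof}

Sections \ref{sec-lift} and \ref{sec-algebra} apply to any subsequence. From now on, $S$ and $(Z^+,D)$ refer to the subsequence just chosen. By concavity and Lemma \ref{geomZ}(i),
\begin{equation}\label{basic}
f+u(0)=f_0,\qquad|u(0)|\leq C,\qquad u(t)\leq u(0)\quad\text{for }t\geq0.
\end{equation}

\subsection{Summary of notation}\label{sec-notation}
\begin{itemize}[leftmargin=*]
\item $m$ is an integer such that $mK_Z$ is Cartier and $m(K_{Z^+}+D)$ is Cartier and generated by a finite set $V\subset S_m$ of $\T$-eigensections.
\item $b:=\frac1m\log|V|^2$. This is a $\T$-invariant smooth function on $Z^\circ$. By \eqref{weight}, $\gamma_\lambda^*b=b+O(|\lambda|)$.
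\item $a:=\eta^m\beta$, where $\beta\neq0$ is an algebraic section of $-mK_Z$ vanishing on $Z\setminus Z^\circ$. This is a regular function on $C_0$, and $Z':=\{a\neq0\}$ is an affine open subset of $Z^\circ$ on which $\eta$ has no zeros.
\item For $g=k\gamma_\lambda$ with $k\in\T$ and $\lambda\in\R$, we set $\omega^g(t):=e^{-\lambda}g^*\omega_\infty(e^\lambda t)$.
\end{itemize}
The flow $\omega^g$ has non-negative scalar curvature and equals $\omega_\infty$ for $t\leq0$. Its potential $u^g$ therefore also satisfies \eqref{basic}. Comparing volume forms gives
\begin{equation}\label{dotug}
\dot u^g(t)=g^*\dot u(e^\lambda t)-\int_0^\lambda\gamma_\mu^*R_Z\,d\mu.
\end{equation}
Hence, uniformly on $Z^\circ$ and for $t\geq0$,
\begin{equation}\label{ug}
u^g(t)-u(0)-tb=e^{-\lambda}g^*\bigl(u(e^\lambda t)-u(0)-e^\lambda tb\bigr)+O(|\lambda|t).
\end{equation}

We will use the following standard form of the maximum principle.
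\begin{itemize}[leftmargin=3em]
\item[(MP)] For each neighbourhood $U'$ of a point $p\in Z^+$, there are a neighbourhood $U\Subset U'$ of $p$ and a compact set $Q\subset U'\cap Z'$ such that $\sup_U\Phi\leq\sup_Q\Phi$ for every plurisubharmonic function $\Phi$ on $U'$.
\end{itemize}
To see this, present $Z^+$ near $p$ as a finite cover of a polydisc. Choose coordinates in which the image of $\{a=0\}$ misses the boundaries of the discs in the first coordinate direction, and apply the maximum principle on the preimages of these discs.

\subsection{A priori $C^0$-estimate}
\begin{prop}\label{C0}
For all $\eps,T>0$, there is a constant $C$ such that
\[
|u(t)-tb|\leq\eps f+C\qquad\text{on }Z^\circ\times[0,T].
\]
\end{prop}

\begin{proof}
We begin with the lower bound. Let $T'\geq\max\{T,T/\eps\}$ be an integer, and lift the elements of $V$ at level $m/T'$. In the limit, Lemma \ref{sup} at time $T'$ gives $u(T')\geq T'b-f-C$. By concavity and \eqref{basic}, $u(t)\geq tb-\frac t{T'}f-C$ for $t\in[0,T']$.

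For the upper bound, let $p\in Z^+$. Choose $\sigma_0\in V$ generating $m(K_{Z^+}+D)$ on the closure of a relatively compact neighbourhood $U'$ of $p$, and take $U$ and $Q$ as in (MP). On $U'\cap Z'$, the function
\[
\Phi^g_t:=f+u^g(t)-\tfrac tm\log|\sigma_0|^2
\]
satisfies $\ddb\Phi_t^g=\omega^g(t)$. We write $\Phi_t$ when $g$ is the identity.

\begin{claim}\label{local}
For each $t>0$, the function $\Phi_t$ is bounded above near $p$.
\end{claim}

\begin{proof}[Proof of Claim \ref{local}]
Let $j$ be a positive multiple of $m$, and set
\[
\psi:=\tfrac jt\bigl(f+u(t)\bigr)+f-(j-1)\log|\eta|^2.
\]
Then $\ddb\psi=\frac jt\omega_\infty(t)+\omega_Z>0$ on the Stein manifold $Z'$. Write $\eta=dy_1\wedge\dots\wedge dy_n$ and $y=(y_1,\dots,y_n)$, and let $z\in U\cap Z'$. We apply the Ohsawa-Takegoshi theorem, in the form given in \cite{Ohs}, to the point $z$ and the functions $y_k-y_k(z)$. It yields a holomorphic function $\phi$ on $Z'$ with
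\[
|\phi(z)|^2=c_ne^{\psi(z)},\qquad\int_{Z'}|\phi|^2e^{-\psi}(1+|y-y(z)|^2)^{-n-1}|\eta|^2\omega_Z^n\leq1.
\]
In terms of $\sigma_z:=\phi\eta^j$, this says that
\begin{gather}
|\sigma_z(z)|^2=c_n|\eta(z)|^2e^{\frac jt(f+u(t))(z)+f(z)},\label{OT1}\\
\int_{Z'}|\sigma_z|^2e^{-\frac jt(f+u(t))-f}(1+|y-y(z)|^2)^{-n-1}\omega_Z^n\leq1.\label{OT2}
\end{gather}
Since $u(t)\leq C$, the section $\sigma_z$ extends to $Z_{\reg}$. It is bounded on $Q$, uniformly in $z$.

Choose $\kappa'>0$ such that $\kappa:=\frac jt+1+\kappa'$ is rational. Then
\[
(j-1,\kappa)=\tfrac jt(t,1)+(-1,1)+\kappa'(0,1).
\]
By \eqref{OT2}, Proposition \ref{lift}(ii) applies with $w_i:=\frac jtu_i(t)+\kappa'u_i(0)$. Thus $\sigma_z$ is liftable, and by Proposition \ref{invariance} it is a limit of elements $\sigma\in S_j$. For such $\sigma$, the quotient $\sigma/\sigma_0^{j/m}$ is holomorphic on $U'$ by Theorem \ref{fg}. So (MP) gives $|\sigma_z|\leq C_j|\sigma_0|^{j/m}$ on $U\cap Z'$, with $C_j$ independent of $z$.

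Evaluate this at $z$, and use \eqref{OT1} together with $|a|\leq C|\eta|^m$. We obtain
\[
\Phi_t+\tfrac t{jm}\log|a|^2\leq C_j\qquad\text{on }U\cap Z'.
\]
As $Z^+$ is normal, the left-hand side extends to a plurisubharmonic function on $U$. Applying (MP) inside $U$, we see that it is bounded above near $p$ independently of $j$. Now let $j\to\infty$.
\end{proof}

By Claim \ref{local}, $u(t)-tb$ is locally bounded above on $Z^+$ for each $t>0$. By \eqref{ug}, the same holds for $u^g(t)-tb$. Hence every $\Phi_t^g$ extends to a plurisubharmonic function on $U'$.

Choose $U'$ so small that $f_0$ oscillates by less than $\eps$ on it. By \eqref{basic}, $\Phi_t^g\leq f_0+Ct$ on $Q$, and so $\Phi_t^g\leq f_0+\eps+Ct$ on $U$. Finitely many such sets $U$ cover the compact set $\{f_0\leq1\}\subset Z^+$. Therefore
\begin{equation}\label{unit}
u^g(t)-u(0)-tb\leq\eps+C_\eps t\qquad\text{on }Z^\circ\cap\{f_0\leq1\},
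\end{equation}
with $C_\eps$ independent of $g$ and of $t>0$.

A point with $f_0=e^\lambda\geq1$ is the image under $g=\gamma_\lambda$ of a point with $f_0=1$. Combining \eqref{ug} and \eqref{unit} at time $e^{-\lambda}t$, we find there that
\[
u(t)-u(0)-tb\leq\eps f_0+C_\eps t\,(1+\log f_0).
\]
As $\eps$ is arbitrary, the upper bound follows.
\end{proof}

\section{Proof of Theorem \ref{thmA}: Self-similarity}\label{sec-A}

Set
\[
v:=f+u-t\dot u.
\]
By \eqref{potential} and concavity,
\begin{equation}\label{v}
\ddb v=\omega_\infty(t)+t\rho_{\omega_\infty(t)},\qquad\partial_tv=tR_{\omega_\infty(t)},\qquad v\geq f_0.
\end{equation}
In particular, $\Box v=-n$ along $\omega_\infty(t)$.

\begin{lemma}[Uniqueness]\label{unique}
Let $u'$ be the potential of a K\"ahler-Ricci flow $\omega'(t)$ on $Z^\circ\times\R$ that has non-negative scalar curvature and equals $\omega_Z(t)$ for $t<0$. If $u'$ satisfies the estimate of Proposition \ref{C0}, then $u'=u$.
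\end{lemma}

\begin{proof}
The difference $w:=u'-u$ vanishes for $t\leq0$ and satisfies
\[
\partial_tw=\log\frac{\omega'(t)^n}{\omega_\infty(t)^n}\leq\Delta_{\omega_\infty(t)}w.
\]
On $Z'\times[0,T]$, the function $B:=v+nt-\log|a|^2+C$ solves $\Box B=0$. By \eqref{v} and Lemma \ref{geomZ}, we can choose $C$ so that
\[
B\geq\tfrac12f+\max\{0,-\log|a|^2\}.
\]
Fix $\eps>0$. By hypothesis, $w\leq\frac\eps4f+C_\eps$. Hence $w-\eps B\to-\infty$ as one leaves every compact subset of $Z'$, uniformly in $t\in[0,T]$. The maximum principle gives $w\leq\eps B$, and so $w\leq0$. The argument is symmetric in $u$ and $u'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Birationality and convergence are given by Lemma \ref{birational} and Proposition \ref{compact}, as are (i) and the sign of the scalar curvature. By \eqref{ug} and Lemma \ref{geomZ}(ii), each $u^g$ satisfies the estimate of Proposition \ref{C0}. So $u^g=u$ by Lemma \ref{unique}. This proves \eqref{selfsim}, together with the $\T$-invariance of $u$.

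We next check that $X$ is the gradient of $v(t)$ with respect to $\omega_\infty(t)$. We have
\[
\omega_\infty(t)=-t\omega_Z+\ddb\bigl((1+t)f+u(t)\bigr),
\]
and all terms are $\T$-invariant. Therefore $X$ is the gradient of
\[
f_t:=-tf+\tfrac X2\cdot\bigl((1+t)f+u(t)\bigr)=f-(1+t)R_Z+\tfrac X2\cdot u(t).
\]
Differentiating \eqref{dotug} in $\lambda$, with $u^g=u$, gives $\frac X2\cdot\dot u+t\ddot u=R_Z$. Thus $\partial_tf_t=-t\ddot u=\partial_tv$. As both functions equal $f$ at $t=-1$, we conclude that $f_t=v(t)$.

At $t=1$, \eqref{v} reads $\rho_{\omega_\infty(1)}+\ddb(-v(1))=-\omega_\infty(1)$. This proves (iii).

At $t=0$, we have $\omega_\infty(0)=\ddb f_0$ and $X=\nabla f_0$. By \eqref{selfsim}, the associated metric $g_0$ satisfies $\mathcal L_Xg_0=2g_0$. Put $r^2:=2f_0$. Then $\operatorname{Hess}(r^2/2)=g_0$ and $|X|^2_{g_0}=X\cdot f_0=r^2$. So $g_0$ is a cone metric on $\{r>0\}$, with radius $r$ and $r\partial_r=X$. Lemma \ref{geomZ}(i) completes the proof of (ii).
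\end{proof}

\section{Proof of Theorem \ref{thmB} and Corollary \ref{corC}: The expander}\label{sec-B}

\subsection{Proof of Theorem \ref{thmB}(i), (ii), and (iv)}
The pair $(Z^+,D)$ and property (i) come from Section \ref{sec-algebra}.

The formula $|\sigma|^2e^{-m(f+u(1))}$ defines a Hermitian metric on $m(K_{Z^+}+D)$ over $Z^\circ$, with curvature $m\,\omega_\infty(1)$. It is locally bounded on $Z^+$ by Proposition \ref{C0}. By concavity,
\[
u(2)-u(1)\leq\dot u(1)\leq u(1)-u(0).
\]
Thus $\dot u(1)-b$ is locally bounded on $Z^+$, and hence so is $v(1)$. This proves (ii).

If $Z$ has canonical singularities, then $\hat D=0$. By Proposition \ref{extension}, $S$ is then the full canonical ring of the resolution $\hat Z$ of $C_0$. So $Z^+$ is the canonical model of $C_0$ and $D=0$. By the negativity lemma, $S_j=H^0(Z,jK_Z)=H^0(C_0,jK_{C_0})$. Hence $Z^+\to C_0$ is small \cite[Lemma 6.2]{KM}. The function $b$ can now be chosen to depend only on $Z$. Any two limits therefore satisfy Proposition \ref{C0} with the same $b$, and coincide by Lemma \ref{unique}. This proves (iv).\qed

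\subsection{Proof of Theorem \ref{thmB}(iii)}
We may assume that $p\notin Z^\circ$. The complement of $\varpi(Z^\circ)$ in $C_0$ has codimension at least two. By the choice of $p$, the same is true of $Z^+\setminus Z^\circ$ near $p$, and $p\notin\supp D$.

Enlarge $m$ so that $m>2T$, the divisor $mK_{M^+}$ is Cartier, and $m(K_{Z^+}+D)$ is very ample. Choose $\sigma_0,\dots,\sigma_n\in S_m$ such that $\sigma_0$ is a generator at $p$ and $z:=(\sigma_k/\sigma_0)_{1\leq k\leq n}$ is a coordinate system centred at $p$. After a linear change of coordinates, there is a product $U\ni p$ of a ball in $\C^2$ with a ball in $\C^{n-2}$ that has the following property: the domain $U_0\subset U$, obtained by replacing the first ball with a thin outer spherical shell, is relatively compact in $Z^\circ$.

Let $s_{k,i}$ be lifts of $\sigma_k$ at level $1$, and put $z_i:=(s_{k,i}/s_{0,i})_{1\leq k\leq n}$. Since $z_i\to z$ smoothly near $\overline{U_0}$, for $i$ large there is a holomorphic map $G_i:U_0\to M^\circ$, asymptotic to $\iota_i$, with $z_i\circ G_i=z$.

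\begin{claim}\label{hartogs}
The map $G_i$ extends to an open embedding $U\to M^+_{\reg}$ whose image contains no zero of $h_i$ or $s_{0,i}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{hartogs}]
Regard $h_i$ and $s_{0,i}$ as sections of $\tau_i^{-1}H$ and $mK_{M^+}+\tau_i^{-1}H$ on $M^+$. Since $H$ is ample on $Y$ and $K_{M^+}$ is ample over $Y$, the set $\{h_is_{0,i}\neq0\}\subset M^+$ is affine. It contains $G_i(U_0)$. By Hartogs' theorem, $G_i$ extends to a holomorphic map from $U$ into this set. The map $z_i$ is regular there, and $z_i\circ G_i=z$ on $U$. So $G_i$ embeds an $n$-dimensional manifold into a normal variety of the same dimension, which proves the claim.
\end{proof}

We pull everything back to $U$ by $G_i$. The $m$-canonical forms $s_{0,i}/h_i$ have no zeros. They converge to $\sigma_0$ on $U_0$, and hence on $U$. For $0\leq t\leq m$, consider
\[
\Phi_i(t):=u_i(t)-\tfrac tm\log|s_{0,i}|^2-\bigl(1-\tfrac tm\bigr)\log|h_i|^2.
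\]
This is a potential for $\omega_i(t)$ off an analytic set of codimension at least two, so it extends to a plurisubharmonic function on $U$. It is bounded above on $U_0$, and hence on $U$. By Lemma \ref{sup} and \eqref{u0}, both $\Phi_i(0)$ and $\Phi_i(m)=-\log\|s_{0,i}\|_m^2$ are bounded below. Since $\ddot\Phi_i\leq C\tau_i$, it follows that $|\Phi_i|+|\dot\Phi_i|\leq C$ when $t$ lies in a compact subinterval of $(0,m)$.

A direct computation gives
\[
\dot\Phi_i=\log\frac{\omega_i(t)^n}{|s_{0,i}/h_i|^{2/m}\,\omega_i^n},\qquad\log\|s_{0,i}\|_t^2=-\Phi_i+(t-m)\dot\Phi_i.
\]
The denominator in the first formula is the volume form defined by $s_{0,i}/h_i$. So $\omega_i(t)^n$ is uniformly comparable to the Euclidean volume form on $U$. The second formula bounds $\|s_{0,i}\|_t$ from below. The Wronskian of $s_{0,i}$ and $s_{k,i}$ is $s_{0,i}^2\,dz_k$, so Lemma \ref{sup} gives $|dz_k|_{\omega_i(t)}\leq C$.

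By Proposition \ref{ST}(iii), the $\omega_i(t)$ are smooth flows on $U$. We have shown that they are uniformly equivalent to the Euclidean metric for $t$ in compact subintervals of $(0,m)$. By \cite{ShW}, they are precompact in $C^\infty_{\loc}(U\times(0,m))$. Every limit is a K\"ahler-Ricci flow, hence real analytic in space, and equals $\omega_\infty(t)$ on $U_0$. It therefore equals $\omega_\infty(t)$ on the connected dense set $U\cap Z^\circ$. This proves (iii).\qed

\subsection{Proof of Corollary \ref{corC}}
Here $\{r>0\}\subset Z^\circ$, so $\omega_\infty$ is smooth on a neighbourhood of the compact set $\{1\leq r\leq2\}\times[-1,1]$. On this set, $\omega_\infty(t)-\omega_\infty(0)=O(|t|)$ with all spatial derivatives. By \eqref{selfsim}, this means that
\[
\bigl|(\nabla^{g_0})^k\bigl(\omega_\infty(\pm1)-\omega_\infty(0)\bigr)\bigr|_{g_0}=O(r^{-2-k})\qquad\text{for all }k\geq0.
\]
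If the canonical model $Z^+$ is smooth, then $\omega_\infty(1)$ is a smooth K\"ahler metric on it, by Theorem \ref{thmB}(iii),(iv). It is thus a complete expanding gradient K\"ahler-Ricci soliton with asymptotic cone $(C_0,g_0)$ and quadratic curvature decay with derivatives. By \cite{CDS}, such a soliton is unique up to biholomorphism, and so it is the one constructed in \cite{CD}.\qed

\begin{thebibliography}{BCHM10}

\bibitem[Bam20a]{Bam1} R.~Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[Bam20b]{Bam3} R.~Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem[Bam23]{Bam2} R.~Bamler, \emph{Compactness theory of the space of super Ricci flows}, Invent. Math. \textbf{233} (2023).

\bibitem[BCD25]{BCD} I.~Babu, R.~Conlon, and A.~Deruelle, \emph{An Aubin continuity path for asymptotically conical toric shrinking gradient K\"ahler-Ricci solitons: openness and a solution for $t=0$}, arXiv:2512.18137.

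\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BG13]{BG} S.~Boucksom and V.~Guedj, \emph{Regularizing properties of the K\"ahler-Ricci flow}, in An introduction to the K\"ahler-Ricci flow, Lecture Notes in Math. 2086, Springer, 2013.

\bibitem[BP10]{BP} B.~Berndtsson and M.~P\u aun, \emph{Bergman kernels and subadjunction}, arXiv:1002.4145.

\bibitem[Cao97]{Cao} H.-D.~Cao, \emph{Limits of solutions to the K\"ahler-Ricci flow}, J. Differential Geom. \textbf{45} (1997).

\bibitem[CCD22]{CCD} C.~Cifarelli, R.~Conlon, and A.~Deruelle, \emph{On finite time Type I singularities of the K\"ahler-Ricci flow on compact K\"ahler surfaces}, arXiv:2203.04380.

\bibitem[CCHZ26]{CCHZ} C.~Cifarelli, R.~Conlon, M.~Hallgren, and J.~Zhang, \emph{Finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I}, arXiv:2609.16733.

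\bibitem[CD20]{CD} R.~Conlon and A.~Deruelle, \emph{Expanding K\"ahler-Ricci solitons coming out of K\"ahler cones}, J. Differential Geom. \textbf{115} (2020).

\bibitem[CDS24]{CDS} R.~Conlon, A.~Deruelle, and S.~Sun, \emph{Classification results for expanding and shrinking gradient K\"ahler-Ricci solitons}, Geom. Topol. \textbf{28} (2024).

\bibitem[CHL26]{CHL} L.~Chen, M.~Hallgren, and L.~Lavoyer, \emph{Expanding soliton models for K\"ahler-Ricci flow near conical singularities}, preprint, 2026.

\bibitem[CHM25]{CHM} R.~Conlon, M.~Hallgren, and Z.~Ma, \emph{Non-collapsed finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I}, preprint, 2025.

\bibitem[Dem82]{Dem} J.-P.~Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982).

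\bibitem[DP10]{DP} J.-P.~Demailly and N.~Pali, \emph{Degenerate complex Monge-Amp\`ere equations over compact K\"ahler manifolds}, Internat. J. Math. \textbf{21} (2010).

\bibitem[DS14]{DS} S.~Donaldson and S.~Sun, \emph{Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. \textbf{213} (2014).

\bibitem[ELN96]{ELN} L.~Ein, R.~Lazarsfeld, and M.~Nakamaye, \emph{Zero-estimates, intersection theory, and a theorem of Demailly}, in Higher-dimensional complex varieties, de Gruyter, 1996.

\bibitem[EZ26]{EZ} C.~Esparza and J.~Zhang, \emph{A Matsushima theorem, uniqueness, and K-polystability for K\"ahler-Ricci shrinkers}, arXiv:2610.03592.

\bibitem[FIK03]{FIK} M.~Feldman, T.~Ilmanen, and D.~Knopf, \emph{Rotationally symmetric shrinking and expanding gradient K\"ahler-Ricci solitons}, J. Differential Geom. \textbf{65} (2003).

\bibitem[GS18]{GS} P.~Gianniotis and F.~Schulze, \emph{Ricci flow from spaces with isolated conical singularities}, Geom. Topol. \textbf{22} (2018).

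\bibitem[HM10]{HM} C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type II}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[HZ26]{HZ} M.~Hallgren and J.~Zhang, \emph{Singular K\"ahler-Ricci shrinkers and polarized Fano fibrations}, arXiv:2605.25213.

\bibitem[JS26]{JS} W.~Jian and J.~Song, \emph{Type I estimates for the K\"ahler-Ricci flow I}, arXiv:2609.39620.

\bibitem[JST23]{JST} W.~Jian, J.~Song, and G.~Tian, \emph{Finite time singularities of the K\"ahler-Ricci flow}, arXiv:2310.07945.

\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Li10]{Li} C.~Li, \emph{On rotationally symmetric K\"ahler-Ricci solitons}, arXiv:1004.4049.

\bibitem[Ohs88]{Ohs} T.~Ohsawa, \emph{On the extension of $L^2$ holomorphic functions II}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988).

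\bibitem[P\u au07]{Paun} M.~P\u aun, \emph{Siu's invariance of plurigenera: a one-tower proof}, J. Differential Geom. \textbf{76} (2007).

\bibitem[PS14]{PS} M.~Popa and C.~Schnell, \emph{On direct images of pluricanonical bundles}, Algebra Number Theory \textbf{8} (2014).

\bibitem[Sho03]{Sho} V.~Shokurov, \emph{Prelimiting flips}, Proc. Steklov Inst. Math. \textbf{240} (2003).

\bibitem[Siu98]{Siu} Y.-T.~Siu, \emph{Invariance of plurigenera}, Invent. Math. \textbf{134} (1998).

\bibitem[Son13]{Song} J.~Song, \emph{Ricci flow and birational surgery}, arXiv:1304.2607.

\bibitem[ST17]{ST} J.~Song and G.~Tian, \emph{The K\"ahler-Ricci flow through singularities}, Invent. Math. \textbf{207} (2017).

\bibitem[SW12]{ShW} M.~Sherman and B.~Weinkove, \emph{Interior derivative estimates for the K\"ahler-Ricci flow}, Pacific J. Math. \textbf{257} (2012).

\bibitem[SZ24]{SZ} S.~Sun and J.~Zhang, \emph{K\"ahler-Ricci shrinkers and Fano fibrations}, arXiv:2410.09661.

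\bibitem[Tak03]{Tak} S.~Takayama, \emph{Local simple connectedness of resolutions of log-terminal singularities}, Internat. J. Math. \textbf{14} (2003).

\bibitem[TZ06]{TZ} G.~Tian and Z.~Zhang, \emph{On the K\"ahler-Ricci flow on projective manifolds of general type}, Chinese Ann. Math. Ser. B \textbf{27} (2006).

\bibitem[WZ26]{WZ} F.~Wang and X.~Zhu, \emph{Singular K\"ahler-Ricci solitons and complete gradient shrinking K\"ahler-Ricci solitons on non-compact manifolds}, arXiv:2611.21051.

\bibitem[Zha12]{Zhang} Q.~S.~Zhang, \emph{Bounds on volume growth of geodesic balls under Ricci flow}, Math. Res. Lett. \textbf{19} (2012).

\end{thebibliography}

\end{document}
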